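\documentclass[11pt]{amsart}
\usepackage[a4paper,hmargin=28mm,vmargin=25mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{hyperref}
\hypersetup{hidelinks}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{mainresult}{Theorem}
\renewcommand{\themainresult}{\Alph{mainresult}}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\g}{\mathfrak g}
\newcommand{\hh}{\mathsf h}
\newcommand{\ii}{\sqrt{-1}}
\newcommand{\Fus}{\operatorname{Fus}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\Gr}{\operatorname{Gr}}
\numberwithin{equation}{section}

\title{Kirillov--Reshetikhin Modules, Cyclic Shifts and Fusion Rings in All Types}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
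\begin{abstract}
Kirillov and Kuniba, Nakanishi, and Suzuki conjectured that the quantum
dimensions of Kirillov--Reshetikhin modules form the positive solution of
the level $\ell$ restricted $Q$-system. Lee refined this to a conjecture
on positivity and periodicity in the fusion ring, and Mizuno conjectured a
formula for the exponents of the associated $Y$-system. The difficulty is
that the highest weights involved leave the level $\ell$ alcove, so that
the classes in the fusion ring are alternating sums. We prove the three
conjectures for every simple Lie algebra and every level. Guided by the
Grassmannian quotient and its cyclic shift in type $A$, we write the
Kirillov--Reshetikhin characters as minors of the powers of one twisted
element of a simply-laced group. At the points of the fusion ring this
element has finite order, and its adjoint action determines the exponents.
We also prove that every simple module whose spectral parameters lie in a
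sufficiently short interval specializes to a tilting module at the
relevant root of unity. In particular, the dual canonical basis of a
Grassmannian has nonnegative image in the fusion ring.
\end{abstract}

\subjclass[2020]{Primary 17B37; Secondary 13F60, 17B67, 81R10.}
\keywords{Kirillov--Reshetikhin modules, $Q$-systems, $Y$-systems, fusion
rings, quantum dimensions, tilting modules, cyclic shifts}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Nakajima~\cite{Nak03} and Hernandez~\cite{Her06} proved that the characters
of Kirillov--Reshetikhin modules satisfy the $Q$-system. For each level
$\ell$, this system has a finite truncation with a unique positive
solution, which enters the dilogarithm identities for the central charges
of conformal field theories~\cite{KNS11,IIKKN}. Kirillov~\cite{Kir89} and
Kuniba, Nakanishi, and Suzuki~\cite[Conjecture~14.2]{KNS11} conjectured
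that this solution consists of the quantum dimensions of the same modules.
In this paper, we prove their conjecture in all types, together with its
refinement by Lee~\cite{Lee17} and the conjecture of Mizuno~\cite{Miz20}
on the linearization at this solution.

\subsection{Restricted $Q$-systems and fusion rings}

Let $\g$ be a complex simple Lie algebra of rank $n$, with nodes $I$, root
system $R$, weight lattice $P$, fundamental weights $\varpi_i$, and Cartan
matrix $c_{ij}=\langle\alpha_i^\vee,\alpha_j\rangle$. Let $r$ be the lacing
number and $h^\vee$ the dual Coxeter number. We normalize $(\cdot|\cdot)$
so that long roots have square length $2$. Put $d_\alpha=r$ for long roots
and $d_\alpha=1$ for short roots. We fix $\ell\geq1$ and write
\[
 d_i=d_{\alpha_i},\qquad t_i=r/d_i,\qquad
 \kappa=\ell+h^\vee,\qquad \hh=rh^\vee .
\]

Let $L(M)$ be the simple module of the quantum loop algebra $U_q(L\g)$ with
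dominant highest monomial $M$ in the variables $Y_{i,p}=Y_{i,q^p}$. We call
$p$ the position of $Y_{i,p}$. The Kirillov--Reshetikhin modules are the
modules $L(Y_{i,p}Y_{i,p+2d_i}\cdots Y_{i,p+2d_i(m-1)})$. Their characters
$Q_{i,m}\in\mathbb Z[P]^W$ do not depend on $p$. They satisfy $Q_{i,0}=1$
and
\begin{equation}\label{eq:Q}
 Q_{i,m}^2=Q_{i,m-1}Q_{i,m+1}+
 \prod_{j\sim i}\ \prod_{k=0}^{-c_{ij}-1}
 Q_{j,\lfloor(c_{ji}m-k)/c_{ij}\rfloor},\qquad m\geq1.
\end{equation}
The level $\ell$ restricted $Q$-system consists of these relations for
$0<m<t_i\ell$, with the boundary condition $Q_{i,t_i\ell}=1$.

Let $P_\ell$ be the set of dominant weights $\mu$ with
$(\mu|\theta)\leq\ell$, where $\theta$ is the highest root. For
$\mu\in P_\ell$, define a point $x_\mu$ of the torus
$\mathbb T=\operatorname{Hom}(P,\mathbb C^\times)$ by
\[
 e^\lambda(x_\mu)=\exp\bigl(2\pi\ii\,(\lambda|\mu+\rho)/\kappa\bigr).
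\]
The fusion ring $\Fus_\ell$ is the quotient of $\mathbb Z[P]^W$ by the
ideal of functions vanishing at all $x_\mu$. The irreducible characters
$\chi_\lambda$, $\lambda\in P_\ell$, form a basis. We call an element
nonnegative if its coefficients in this basis are nonnegative. The quantum
dimension of $f$ is $f(x_0)$, and $\chi_\lambda(x_0)>0$ for
$\lambda\in P_\ell$. We write $f^*$ for the dual character.

Lee~\cite{Lee13,Lee17} proved the conjecture of Kirillov and Kuniba,
Nakanishi, and Suzuki in the classical types. Gleitz~\cite{Gle14} proved it
in type $E_6$, and proved positivity at some of the nodes in types $E_7$
and $E_8$. These proofs use explicit decompositions of $Q_{i,m}$ into
irreducible characters. Lee~\cite{Lee17} also stated a stronger conjecture
in $\Fus_\ell$ and proved it in some cases. Mizuno~\cite{Miz20} proved his
conjecture in type $A_1$ and, at level $2$, in type $A_n$.
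Takenaka~\cite{Tak24} proved it at level $2$ in types $B_n$ and $D_n$. To
our knowledge, none of the three conjectures was known in general.

\subsection{Grassmannian quotients and cyclic shifts}

In type $A$, Hernandez and Leclerc~\cite{HL10} identified the Grothendieck
ring of a category of $U_q(L\g)$-modules with the quotient of
$\mathbb C[\Gr(k,k+\ell)]$ in which the non-wrapping consecutive minors are
set to $1$. Li~\cite{Li26} quantized this quotient and matched its dual
canonical basis with the simple modules. He also corrected the cyclic shift
by frozen variables so that it acts on the localized quotient.

The idea that we take from~\cite{Li26} is to study the modules through the
cyclic shift on such a normalized quotient. We need only its commutative
form, but we need it in all types. We replace Pl\"ucker coordinates by
minors in a simply-laced group $G$ obtained by unfolding $\g$. The points
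$x_\mu$ then give periodic configurations, on which the shift acts by an
element $\gamma$ of $G\rtimes\langle\sigma\rangle$, where $\sigma$ is a
diagram automorphism. The frozen modules become invertible in $\Fus_\ell$.

Several ingredients are known. The unfolding and its reduced words are due
to Fujita and Oh~\cite{FO21}; see also~\cite{VV25}. The element $\gamma$
lies in a twisted form of Steinberg's cross-section~\cite{Ste65}. Its
triangular form is a difference Miura transformation~\cite{FRS98}; see
\cite{Zei26} for the relation with fundamental $q$-characters. Generalized
minors were used for $Q$-systems by Williams~\cite{Wil15}, for
$QQ$-systems in~\cite{GHL24}, and for Zamolodchikov periodicity by Shen and
Weng~\cite{SW21}. The fixed points of the cyclic shift on a Grassmannian
were determined by Karp~\cite{Kar19}.

\subsection{Positivity and periodicity}

The weight $t_i\varpi_i$ is the $i$th fundamental coweight. Put
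\[
 J_i(x_\mu)=\exp\bigl(2\pi\ii\,(t_i\varpi_i|\mu)\bigr),\qquad
 \varsigma_i=\exp\bigl(2\pi\ii\,(t_i\varpi_i|\rho)\bigr)\in\{\pm1\}.
\]
Thus $J_i$ is the simple current attached to the class of this coweight
modulo the coroot lattice. Statements (i)--(iv) below form Lee's
conjecture.

\begin{mainresult}[Theorem~\ref{thm:lee}]\label{thm:A}
For every $\g$, every $\ell\geq1$, and every $i\in I$, the following hold
in $\Fus_\ell$.
\begin{enumerate}
\item[(i)] $Q_{i,m}$ is nonzero and nonnegative for $0\leq m\leq t_i\ell$.
\item[(ii)] $Q_{i,t_i\ell-m}=J_iQ_{i,m}^*$ for $0\leq m\leq t_i\ell$. In
particular, $Q_{i,t_i\ell}=J_i$.
\item[(iii)] $Q_{i,m}=0$ for $t_i\ell<m<t_i\kappa$.
\item[(iv)] $Q_{i,m+t_i\kappa}=\varsigma_iJ_iQ_{i,m}$ for $m\geq0$.
\end{enumerate}
The quantum dimensions $q_{i,m}=Q_{i,m}(x_0)$ form the positive solution of
the restricted $Q$-system. They satisfy $q_{i,m}=q_{i,t_i\ell-m}$ for
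$0\leq m\leq t_i\ell$, and $q_{i,m}<q_{i,m+1}$ for
$0\leq m<\lfloor t_i\ell/2\rfloor$.
\end{mainresult}

Positivity holds for a much larger class of modules. Put
$\zeta=\exp(\pi\ii/(r\kappa))$.

\begin{mainresult}[Theorem~\ref{thm:positive}]\label{thm:B}
Let $M$ be a dominant monomial whose positions lie in an interval of
$2r\ell+\hh$ consecutive integers. Then the specialization of $L(M)$ at
$q=\zeta$ is a tilting $U_\zeta(\g)$-module, and the character of $L(M)$ is
nonnegative in $\Fus_\ell$. If the positions lie in an interval of $2r\ell$
consecutive integers, then $L(M)$ has positive quantum dimension.
\end{mainresult}

Both bounds are sharp for $\mathfrak{sl}_2$, where $Q_{1,\ell+1}=0$ and
$Q_{1,\ell+2}=-\chi_{\ell\varpi_1}$ in $\Fus_\ell$.

\subsection{Exponents of $Y$-systems}

For $\ell\geq2$, the restricted $Y$-system has a unique positive constant
solution. Let $\mathsf J$ be the derivative of its time evolution at this
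solution; see Section~\ref{subsec:linear}. The arguments of the eigenvalues
of $\mathsf J$ define the exponents of~\cite{Miz20}. The following formula
is Mizuno's conjecture.

\begin{mainresult}[Theorem~\ref{thm:exponents}]\label{thm:C}
For every $\g$ and every $\ell\geq2$,
\begin{equation}\label{eq:mizuno}
 \det(X-\mathsf J)=
 \prod_{i\in I}\frac{X^{r\kappa}-1}{X^{d_i}-1}\ \cdot\
 \prod_{\alpha\in R}
 \Bigl(X^{d_\alpha}-e^{2\pi\ii\,(\alpha|\rho)/\kappa}\Bigr)^{-1}.
\end{equation}
\end{mainresult}

\subsection{Organization of the paper}

Section~\ref{sec:minors} solves the $T$-system by minors in the unfolded
group. Section~\ref{sec:shift} determines the conjugacy class of $\gamma$
and deduces periodicity. Section~\ref{sec:tilting} proves the tilting
property and Theorems~\ref{thm:A} and~\ref{thm:B}.
Section~\ref{sec:exponents} proves Theorem~\ref{thm:C}.

\section{Minors in the unfolded group and the $T$-system}\label{sec:minors}

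In this section, we attach a simply-laced group to $\g$ and consider a
bi-infinite product in this group. We show that its minors satisfy the
$T$-system, and we compute the minors of the inverse products.

\subsection{Sites and the unfolded diagram}

Choose $\epsilon_i\in\mathbb Z/2$ such that
$\epsilon_i-\epsilon_j\equiv\min(d_i,d_j)$ whenever $i\sim j$. A
\emph{site} is a pair $(i,p)\in I\times\mathbb Z$ with $p\equiv\epsilon_i$.
Its position is $p$, and its \emph{color} is $(i,p\bmod2d_i)$. We say that
this color lies over $i$.

Join the colors of $(i,p)$ and $(j,p')$ if $i\sim j$ and either
$d_i\ne d_j$ or $p'\equiv p+d_i\pmod{2d_i}$. The resulting graph $\Gamma$ is
the Dynkin diagram of $\g$ when $r=1$. It has type $A_{2n-1}$, $D_{n+1}$,
$E_6$, $D_4$ when $\g$ has type $B_n$, $C_n$, $F_4$, $G_2$, respectively.
The translation $p\mapsto p+2$ induces an automorphism $\sigma$ of $\Gamma$
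of order $r$. Distinct sites with the same position have distinct
non-adjacent colors.

Let $w(p)$ be the product of the commuting simple reflections of $\Gamma$
given by the sites at position $p$. Let $w_0$ be the longest element. For
every $p$,
\begin{equation}\label{eq:reduced}
 w(p)w(p+1)\cdots w(p+\hh-1)=w_0
 \quad\text{is a reduced expression.}
\end{equation}
For $r=1$ this is the classical statement on bipartite Coxeter elements. In
general it is the result of~\cite[Section~3]{FO21} on compatible readings,
applied to the $Q$-datum whose height function selects the last site of
each color before $p+\hh$. In particular, $\Gamma$ has $n\hh/2$ positive
roots. If a color $\imath$ lies over $i$, then its image $\imath^*$ under
$-w_0$ lies over the node $i^*$ dual to $i$.

Let $G$ be the simply connected group of type $\Gamma$, so that
\begin{equation}\label{eq:dimG}
 \dim G=n\hh+\sum_{i\in I}d_i .
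\end{equation}
Fix a pinning $\varphi_\imath:SL_2\to G$, with maximal torus $H$, unipotent
subgroups $N,N^-$, and Chevalley generators $E_\imath,F_\imath$. We extend
$\sigma$ to the pinned automorphism of $G$. Put
\[
 \bar s_\imath=\varphi_\imath\begin{pmatrix}0&-1\\1&0\end{pmatrix},\qquad
 g_\imath(a)=\exp(aE_\imath)\bar s_\imath
 =\varphi_\imath\begin{pmatrix}a&-1\\1&0\end{pmatrix}.
\]
Let $\bar w$ be the lift of $w$ defined by any reduced expression.

\subsection{The $T$-system}

Let $a=(a_s)$ be a family of elements of a commutative $\mathbb C$-algebra,
indexed by the sites. Let $g(p)$ be the product of the commuting elements
$g_\imath(a_s)$, where $s$ has position $p$ and $\imath$ is its color. For
$p\leq p'$, put
\[
 g_{p,p'}=g(p)g(p+1)\cdots g(p'-1),\qquad g_{p',p}=g_{p,p'}^{-1}.
\]

Let $v_\imath$ be a highest weight vector of the fundamental representation
$V(\varpi_\imath)$ of $G$. Let $v_\imath^*$ be the dual weight covector,
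and put $D_\imath(g)=v_\imath^*gv_\imath$. This minor is invariant under
$N^-$ on the left, under $N$ on the right, and under
$\varphi_\jmath(SL_2)$ on both sides for $\jmath\ne\imath$. For a site
$(i,p)$ of color $\imath$ and $m\geq0$, define
\[
 T_{i,m}(p)=D_\imath(g_{p,p+2d_im}).
\]
Then $T_{i,0}(p)=1$ and $T_{i,1}(p)=a_{i,p}$. If $[p_1,p_2)$ contains $m$
sites of color $\imath$, the first being $(i,p)$, then
$D_\imath(g_{p_1,p_2})=T_{i,m}(p)$.

\begin{lemma}\label{lem:T}
For a site $(i,p)$ of color $\imath$ and $m\geq1$,
\begin{equation}\label{eq:T}
 T_{i,m}(p)T_{i,m}(p+2d_i)=T_{i,m+1}(p)T_{i,m-1}(p+2d_i)
 +\prod_{\jmath\sim\imath}D_\jmath(g_{p,p+2d_im}).
\end{equation}
\end{lemma}

\begin{proof}
Put $b=a_{i,p}$ and $b'=a_{i,p+2d_im}$, and write
$g_{p,p+2d_im+1}=g_\imath(b)Zg_\imath(b')$. Let $\Xi$ be the $2\times2$
matrix of coefficients of $Z$ at the weight vectors $v_\imath$ and
$\bar s_\imath v_\imath$. By~\cite[Theorem~1.17]{FZ99}, we have
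$\det\Xi=\prod_{\jmath\sim\imath}D_\jmath(Z)$. This is the last term
of~\eqref{eq:T}, because adjacent colors never share a position. The
definitions give
\[
 \begin{pmatrix}1&0\\b&-1\end{pmatrix}\Xi
 \begin{pmatrix}1&b'\\0&1\end{pmatrix}
 =\begin{pmatrix}T_{i,m-1}(p+2d_i)&T_{i,m}(p+2d_i)\\
 T_{i,m}(p)&T_{i,m+1}(p)\end{pmatrix}.
\]
Taking determinants proves the lemma.
\end{proof}

Let $j\sim i$, and count the sites in $[p,p+2d_im)$ of the colors over $j$
adjacent to $\imath$. If $d_j=d_i$, there is one such color, with $m$
sites. If $d_j<d_i$, there is one, with $rm$ sites. If $d_j>d_i$, there are
$r$ colors, with $\lfloor(m+k)/r\rfloor$ sites for $0\leq k<r$.
Thus~\eqref{eq:T} is the $T$-system of $\g$ in one parity
class~\cite{KNS11}. It becomes~\eqref{eq:Q} when $a_{i,p}$ is independent
of $p$.

\subsection{Minors of inverse products}

Let $0\leq p'-p\leq\hh$ and $w=w(p)\cdots w(p'-1)$. This expression is
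reduced by~\eqref{eq:reduced}. Moving the elements $\bar s_\imath$ to the
right or to the left gives
\begin{equation}\label{eq:short}
 g_{p,p'}\in N\bar w\cap\bar wN^-.
\end{equation}
The central element $\bar w_0^{\,2}$ acts on $V(\varpi_\imath)$ by a sign,
which we denote by $\delta_\imath$.

\begin{lemma}\label{lem:inverse}
\leavevmode
\begin{enumerate}
\item[(a)] Let $p<p'<p+2\hh$. If both $[p,p')$ and $[p',p+2\hh)$ contain a
site of color $\imath$, then $D_\imath(g_{p',p})=0$.
\item[(b)] If $p'\geq p+2\hh$, then
$D_\imath(g_{p',p})=\delta_\imath D_{\imath^*}(g_{p+\hh,p'-\hh})$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $p'\leq p+\hh$, then $g_{p',p}\in\bar w^{-1}N$ by~\eqref{eq:short}. The
reflection $s_\imath$ occurs in the reduced expression of $w$, so
$w\varpi_\imath\ne\varpi_\imath$ and the minor vanishes.

If $p+\hh<p'<p+2\hh$, put $w'=w(p+\hh)\cdots w(p'-1)$. Then
$g_{p',p}\in N^-(\bar w_0\bar w')^{-1}N$. By~\eqref{eq:reduced}, the element
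$(w_0w')^{-1}$ has the reduced expression $w(p')\cdots w(p+2\hh-1)$, which
contains $s_\imath$. The minor vanishes again, proving (a).

For (b), put $Z=g_{p+\hh,p'-\hh}$. Then
$g_{p',p}\in N^-\bar w_0^{-1}Z^{-1}\bar w_0^{-1}N$, and hence
\[
 D_\imath(g_{p',p})=\delta_\imath D_\imath(\bar w_0^{-1}Z^{-1}\bar w_0).
\]
The last minor is the diagonal coefficient of $Z^{-1}$ at the lowest weight
of $V(\varpi_\imath)$. It equals the diagonal coefficient of $Z$ at the
highest weight of the dual module $V(\varpi_{\imath^*})$.
\end{proof}

\section{The cyclic shift and Kirillov--Reshetikhin characters}
\label{sec:shift}

We now consider constant families, for which $a_{i,p}=a_i$ is independent
of $p$. In this case $g(p+2)=\sigma(g(p))$. The shift of positions by $2$
is therefore implemented by
\[
 \gamma=g_{0,2}\,\sigma\in G\rtimes\langle\sigma\rangle,\qquad
 g_{0,2k}=\gamma^k\sigma^{-k}.
\]
We first put $\gamma$ in triangular form and then evaluate at the points
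$x_\mu$.

\subsection{A triangular form of the shift}

Identify $P$ with the lattice of $\sigma$-invariant weights of $G$ by
$\varpi_i=\sum_\imath\varpi_\imath$, where $\imath$ runs over the colors
over $i$. Then $\alpha_i=\sum_\imath\alpha_\imath$. Restriction of
characters gives a homomorphism $H\to\mathbb T$.

\begin{proposition}\label{prop:miura}
Let $x\in\mathbb T$ and $a_{i,p}=Q_{i,1}(x)$. Then $T_{i,m}(p)=Q_{i,m}(x)$
for all $m\geq0$. Moreover, $\gamma$ is conjugate under $N$ to an element
of $N^-\tau\sigma$, where $\tau\in H$ maps to $x$.
\end{proposition}

\begin{proof}
We construct a constant family with the second property and then identify
its minors.

\smallskip\noindent\emph{The change of frames.}
For a color $\imath$ over $i$, put $y_i=e^{\varpi_i}(x)$ and
\[
 b_\imath=\varphi_\imath\begin{pmatrix}y_i&0\\1&y_i^{-1}\end{pmatrix}
 =\exp(y_iE_\imath)\,\bar s_\imath\exp(y_i^{-1}E_\imath)
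 =\exp(y_i^{-1}F_\imath)\,\alpha_\imath^\vee(y_i).
\]
Define $b(p)$ and $b_{p,p'}$ from these elements in the same way as $g(p)$
and $g_{p,p'}$. Then $b_{0,2}\in N^-\tau$ for some $\tau\in H$. The
positions $0$ and $1$ contain exactly one site over each node, so $\tau$
maps to $x$.

Each element of $N\overline{w(p)}N$ is uniquely of the form $g(p)u^{-1}$,
with $u\in N$ and with some parameters $a_s$ at position $p$. Starting from
any $p_0$ and $u_{p_0}=1$, we can therefore define $u_p\in N$ and $a_s$
recursively by
\[
 u_p^{-1}b(p)=g(p)u_{p+1}^{-1}.
\]
For $p\geq p_0+\hh$, equation~\eqref{eq:short} gives
$b_{p-\hh,p}\in N\bar w_0u_p^{-1}$. By uniqueness in the Bruhat
decomposition, this condition determines $u_p$ independently of $p_0$.
Letting $p_0$ tend to $-\infty$, we obtain $u_p$ and $a_s$ for all
positions, with $u_{p+2}=\sigma(u_p)$. Hence the family $a$ is constant and
$\gamma=u_0^{-1}b_{0,2}\,\sigma u_0$.

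Write $Q'_{i,m}(x)=T_{i,m}(p)$ for this family. It remains to prove that
$Q'_{i,m}=Q_{i,m}$, since the case $m=1$ identifies $a$.

\smallskip\noindent\emph{Expansion of the minors.}
Fix a color $\imath$ over $i$. The covector
$\lambda=v_\imath^*\bar w_0^{-1}$ satisfies $\lambda u=\lambda$ for
$u\in N$. Together with~\eqref{eq:short}, this gives
\[
 Q'_{i,m}(x)=\lambda\,b_{-\hh,2d_im}\,v_\imath .
\]
List the sites in $[-\hh,2d_im)$ by increasing position. Let
$\imath_1,\ldots,\imath_K$ be their colors and $i_1,\ldots,i_K$ their
nodes. Expanding the exponentials, we obtain
\[
 Q'_{i,m}=\sum_{c\in\mathbb Z_{\geq0}^K}
 \bigl(\lambda F_{\imath_1}^{(c_1)}\cdots F_{\imath_K}^{(c_K)}v_\imath\bigr)
 e^{\omega(c)},\qquad
 \omega(c)=\sum_{k}\bigl(\langle\alpha_{\imath_k}^\vee,\mu_k\rangle-c_k\bigr)
 \varpi_{i_k},
\]
where $\mu_k=\varpi_\imath-\sum_{l>k}c_l\alpha_{\imath_l}$.

A \emph{move} at the node $j$ transfers one unit of $c$ from a site over
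$j$ to the next site of the same color. It lowers the coefficients in
$\omega(c)$ at both sites by $1$. It raises the coefficient by $1$ at every
intermediate site of adjacent color, and there are $-c_{j'j}$ such sites
over each $j'\sim j$. Hence the move replaces $\omega(c)$ by
$\omega(c)-\alpha_j$.

The first $L=n\hh/2$ colors form a reduced word for $w_0$. Put
$\nu_k=s_{\imath_k}\cdots s_{\imath_1}w_0\varpi_\imath$ for $k\leq L$, and
$\nu_k=\varpi_\imath$ for $k\geq L$. Define $c^0$ by
$\nu_k-\nu_{k-1}=c_k^0\alpha_{\imath_k}$. This term has coefficient
$\lambda\bar w_0v_\imath=1$, and $\omega(c^0)=m\varpi_i$.

For $k\leq L$, the covectors
$\lambda F_{\imath_1}^{(c_1)}\cdots F_{\imath_k}^{(c_k)}$ span a Demazure
module in $V(\varpi_\imath)^*$ with extremal weight $-\nu_k$. Thus every
$c$ with nonzero coefficient satisfies $\mu_k\leq\nu_k$ for all $k$. For
each color, the partial sums of $c$ are therefore at most those of $c^0$,
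and the total sums agree. It follows that $c$ is obtained from $c^0$ by
moves.

Let $\mathfrak m$ be the maximal ideal of
$\mathbb C[[e^{-\alpha_j}:j\in I]]$. We have shown that
$e^{-m\varpi_i}Q'_{i,m}\in1+\mathfrak m$. Terms obtained by a bounded
number of moves involve only a bounded initial segment of sites. Their
coefficients are thus independent of $m$ for large $m$. Hence
$e^{-m\varpi_i}Q'_{i,m}$ converges as $m\to\infty$.

\smallskip\noindent\emph{Comparison.}
We use the uniqueness argument of~\cite{KNT02}. By~\cite{Nak03,Her06}, the
elements $e^{-m\varpi_i}Q_{i,m}$ also lie in $1+\mathfrak m$ and converge.
Both families satisfy~\eqref{eq:Q}. After division by $e^{2m\varpi_i}$, the
last term of~\eqref{eq:Q} acquires the factor $e^{-m\alpha_i}$.

Suppose that the two normalized families agree modulo $\mathfrak m^k$,
where $k\geq1$. Let $\beta_{i,m}$ be their difference modulo
$\mathfrak m^{k+1}$. Then $\beta_{i,0}=0$ and
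$2\beta_{i,m}=\beta_{i,m-1}+\beta_{i,m+1}$, so
$\beta_{i,m}=m\beta_{i,1}$. Convergence forces $\beta_{i,1}=0$. Induction
on $k$ gives $Q'_{i,m}=Q_{i,m}$.
\end{proof}

\subsection{The shift at the points of the fusion ring}

No $\sigma$-orbit in $\Gamma$ contains two adjacent vertices. We may
therefore use the standard facts on folding~\cite[Section~7.9]{Kac90}.
Taking sums gives a bijection from the $\sigma$-orbits of roots of $G$ to
$R$. The orbit corresponding to $\alpha$ has $d_\alpha$ elements, and
$\sigma^{d_\alpha}$ acts trivially on its root spaces. If $\tau\in H$ maps
to $x$, it follows that
\begin{equation}\label{eq:adjoint}
 \det\bigl(X-\Ad(\tau\sigma)\mid\Lie G\bigr)
 =\prod_{i\in I}(X^{d_i}-1)\prod_{\alpha\in R}\bigl(X^{d_\alpha}-e^\alpha(x)\bigr).
\end{equation}

\begin{proposition}\label{prop:central}
Let $\mu\in P_\ell$ and $a_{i,p}=Q_{i,1}(x_\mu)$. Then $\gamma$ is
conjugate under $G$ to $\tau\sigma$, where $\tau$ maps to $x_\mu$. There is
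a central element $z\in G$ such that $g_{p,p+2r\kappa}=z$ for all $p$. For
a color $\imath$ over $i$, it acts on $V(\varpi_\imath)$ by
$\varsigma_iJ_i(x_\mu)$.
\end{proposition}

\begin{proof}
For $\alpha>0$ we have $0<(\alpha|\mu+\rho)<\kappa$, so
$e^\alpha(x_\mu)\ne1$. Thus $\Ad(\tau\sigma)-1$ is invertible on
$\Lie N^-$. By induction along the lower central series, every element of
$N^-\tau\sigma$ is conjugate under $N^-$ to $\tau\sigma$. The first
assertion now follows from Proposition~\ref{prop:miura}.

Put $z=(\tau\sigma)^{r\kappa}\in H$. A weight $\eta$ of $G$ takes on $z$
the value $e^{\kappa\bar\eta}(x_\mu)$, where
$\bar\eta=\sum_{k=0}^{r-1}\sigma^k\eta\in P$. For $\eta=\alpha_\imath$, the
weight $\bar\eta=t_i\alpha_i$ is the simple coroot, so the value is $1$.
Hence $z$ is central. For $\eta=\varpi_\imath$, we have
$\bar\eta=t_i\varpi_i$, and the value is $\varsigma_iJ_i(x_\mu)$. Finally,
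$g_{0,2r\kappa}=\gamma^{r\kappa}=z$. Since $g(p+2r\kappa)=g(p)$, every
$g_{p,p+2r\kappa}$ is conjugate to this element.
\end{proof}

\begin{corollary}\label{cor:periodic}
Statements \textup{(iii)} and \textup{(iv)} of Theorem~\ref{thm:A} hold.
For a color $\imath$ over $i$, we have in $\Fus_\ell$
\begin{equation}\label{eq:symmetry}
 Q_{i,t_i\ell-m}=\delta_\imath\varsigma_iJ_iQ_{i,m}^*,\qquad
 0\leq m\leq t_i\ell .
\end{equation}
\end{corollary}

\begin{proof}
It suffices to evaluate at each $x_\mu$. Propositions~\ref{prop:miura}
and~\ref{prop:central} give, for $m\geq0$,
\[
 Q_{i,m}(x_\mu)=D_\imath(g_{0,2d_im})
 =\varsigma_iJ_i(x_\mu)\,D_\imath\bigl(g_{0,-2d_i(t_i\kappa-m)}\bigr).
\]
For $m\geq t_i\kappa$, this is (iv). For $t_i\ell<m<t_i\kappa$, apply
Lemma~\ref{lem:inverse}(a) with $p=-2d_i(t_i\kappa-m)$ and $p'=0$. The
lengths of both intervals are positive multiples of $2d_i$, so the minor
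vanishes. For $m\leq t_i\ell$, Lemma~\ref{lem:inverse}(b) identifies the
minor with $\delta_\imath Q_{i^*,t_i\ell-m}(x_\mu)$. Since
$Q_{i^*,k}=Q_{i,k}^*$ for all $k$, this gives~\eqref{eq:symmetry}.
\end{proof}

\section{Tilting modules and positivity in the fusion ring}\label{sec:tilting}

We first recall the facts that we need on $q$-characters and on
specialization at roots of unity. We then pass from fundamental modules to
simple modules by induction and prove Theorems~\ref{thm:A}
and~\ref{thm:B}.

\subsection{Characters and specialization}

Here $q$ is an indeterminate, and all modules are finite-dimensional of
type~$1$. A monomial is right-negative if its variables of largest position
occur only with negative exponents. We use two properties of
$q$-characters.
\begin{enumerate}
\item[(Q1)] All positions in $\chi_q(L(Y_{i,p}))$ lie in $[p,p+\hh]$. The
left and right duals of $L(Y_{i,p})$ are the modules $L(Y_{i^*,p\pm\hh})$;
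see~\cite[Section~6]{FM01}.
\item[(Q2)] Every monomial of $\chi_q(L(Y_{i,p}Y_{i,p+2d_i}\cdots Y_{i,p'}))$
other than the highest one is right-negative, with largest position at
least $p'+2d_i$; see~\cite[Section~4]{Her06}.
\end{enumerate}

Let $U_\zeta(\g)\subset U_\zeta(L\g)$ be the specializations at $q=\zeta$
of the divided power forms. Positions are now taken modulo $2r\kappa$. The
following facts are proved in~\cite{CP97} and~\cite[Sections~2--3]{FM02};
the coproduct formulas come from~\cite{Dam98}.
\begin{enumerate}
\item[(R1)] The simple modules $L_\zeta(M)$ are highest $\ell$-weight
modules, indexed by dominant monomials. There is a multiplicative character
$\chi_\zeta$. The monomial $M$ occurs once in $\chi_\zeta(L_\zeta(M))$, and
the other monomials have lower weight.
\item[(R2)] Each $L(M)$ has an integral form. The $\zeta$-character of its
specialization is obtained from $\chi_q(L(M))$ by setting $q=\zeta$.
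\item[(R3)] There is a triangular decomposition $U_\zeta(L\g)=U^-U^0U^+$.
Let $v$ be a highest vector of $L_\zeta(M)$, and let $V$ be any module.
Then $V\otimes v$ is stable under $U^0U^+$, and its $\ell$-weights are
those of $V$ multiplied by $M$.
\end{enumerate}
For the opposite convention on the coproduct, the tensor factors in (R3)
and below are to be interchanged.

A $U_\zeta(\g)$-module is tilting if it has a Weyl filtration and a good
filtration, that is, a filtration by dual Weyl modules. Duality exchanges
the two conditions. We use the following results~\cite{AP95,Saw06}.
\begin{enumerate}
\item[(T1)] Modules with a good filtration are closed under extensions,
tensor products, and cokernels of injective maps between them.
\item[(T2)] The indecomposable tilting module of highest weight $\lambda$
has character $\chi_\lambda$ if $\lambda\in P_\ell$. Otherwise its
character is zero in $\Fus_\ell$.
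\end{enumerate}

\subsection{The tilting property}

Let $\Omega$ be an interval of at most $2r\ell+\hh$ consecutive integers. A
monomial is \emph{supported in $\Omega$} if all its positions lie in
$\Omega$. By (Q1), the $q$-characters of fundamental modules supported in
$\Omega$ involve only positions in an interval of
$2r\ell+2\hh=2r\kappa$ integers. Distinct positions in this interval remain
distinct at $q=\zeta$. We can therefore compute with their
$\zeta$-characters using integer positions.

\begin{lemma}\label{lem:fundamental}
The specialization of $L(Y_{i,p})$ is the simple module $L_\zeta(Y_{i,p})$.
Its restriction to $U_\zeta(\g)$ is tilting.
\end{lemma}

\begin{proof}
By (Q2), (R2), and the preceding remark, the $\zeta$-character of the
specialization has only one dominant monomial, with multiplicity one. The
specialization is therefore simple, for every choice of integral form.

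Up to a spectral shift, which does not change the action of the finite type
subalgebra, $L(Y_{i,p})$ has a global basis~\cite[Section~5]{Kas02}. It is
thus a based $U_q(\g)$-module. By~\cite[Section~27.1]{Lus93}, it has a
filtration by based submodules with simple based quotients. Specializing
the span of the global basis gives a Weyl filtration of
$L_\zeta(Y_{i,p})$. By (Q1), this module is also the dual of a fundamental
module. Hence it has a good filtration.
\end{proof}

\begin{lemma}\label{lem:closed}
Consider a tensor product of fundamental modules supported in $\Omega$,
either for generic $q$ or at $q=\zeta$. The highest monomial of each
composition factor is supported in $\Omega$.
\end{lemma}

\begin{proof}
Such a monomial is dominant and is a product of one monomial from each
fundamental character. By (Q1), its positions are at least $\min\Omega$.
If all factors are highest monomials, there is nothing more to prove.
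Otherwise, let $p$ be the largest position in the factors that are not
highest. By (Q2), their product has a negative exponent at position $p$.
Only the highest factors can cancel it. Thus $p\in\Omega$, and no position
exceeds $\max\Omega$.
\end{proof}

\begin{proposition}\label{prop:tilting}
If $M$ is dominant and supported in $\Omega$, then $L_\zeta(M)$ is a
tilting $U_\zeta(\g)$-module.
\end{proposition}

\begin{proof}
We first prove that $L_\zeta(M)$ has a good filtration, by induction on
$(\operatorname{wt}M|\rho)$. By Lemma~\ref{lem:fundamental}, we may assume
that $M=YM'$, where $Y$ is a variable of largest position in $M$ and
$M'\ne1$. Put $V=L_\zeta(Y)$ and $B=V\otimes L_\zeta(M')$. By induction and
(T1), the module $B$ has a good filtration.

Let $v$ be a highest vector of $L_\zeta(M')$. Since $v$ generates
$L_\zeta(M')$, the subspace $V\otimes v$ generates $B$. By (R3), we have
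$B=U^-(V\otimes v)$. The highest vector of any simple quotient of $B$
therefore lies in the image of $V\otimes v$. Its highest monomial is $Y'M'$
for some monomial $Y'$ of $\chi_\zeta(V)$. If $Y'\ne Y$, then (Q2) shows
that $Y'$ has a negative exponent at a position larger than all positions
of $M'$. Thus $Y'M'$ is not dominant. It follows that $Y'=Y$, and we obtain
an exact sequence
\[
 0\longrightarrow B'\longrightarrow B\longrightarrow L_\zeta(M)\longrightarrow0.
\]

The module $B$ is a subquotient of a tensor product of fundamental modules
supported in $\Omega$. By Lemma~\ref{lem:closed}, the highest monomials of
the composition factors of $B'$ are supported in $\Omega$. Their weights
are strictly lower than that of $M$. By induction and (T1), $B'$ has a good
filtration, and hence so does $L_\zeta(M)$.

Finally, $L_\zeta(M)^*$ is a composition factor of a tensor product of
fundamental modules supported in a translate of $\Omega$, by (Q1).
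Lemma~\ref{lem:closed} and the first part, applied to this translate, give
it a good filtration. Thus $L_\zeta(M)$ has a Weyl filtration.
\end{proof}

\subsection{Positivity and quantum dimensions}

\begin{theorem}\label{thm:positive}
Let $M$ be a dominant monomial supported in $\Omega$. Then the
specialization of $L(M)$ is tilting, and its character is nonnegative in
$\Fus_\ell$. If $|\Omega|\leq2r\ell$, its quantum dimension is positive.
\end{theorem}

\begin{proof}
The module $L(M)$ is a composition factor of a tensor product of
fundamental modules supported in $\Omega$. By (R2) and
Lemma~\ref{lem:closed}, the composition factors of its specialization have
highest monomials supported in $\Omega$. They are tilting by
Proposition~\ref{prop:tilting}, so the specialization is tilting.
Nonnegativity follows from (T2).

For the last assertion, we may assume that $\Omega=[0,2r\ell)$. Consider
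the frozen monomials
\[
 Z_{i,p}=\prod_{k=0}^{t_i\ell-1}Y_{i,p+2d_ik},\qquad i\in I,\quad0\leq p<2d_i.
\]
The module $L(Z_{i,p})$ has character $Q_{i,t_i\ell}$. Its quantum
dimension is nonnegative by the first part, and it equals
$\delta_\imath\varsigma_i=\pm1$ by~\eqref{eq:symmetry}. Hence
\begin{equation}\label{eq:sign}
 Q_{i,t_i\ell}(x_0)=\delta_\imath\varsigma_i=1.
\end{equation}

Every variable with position in $\Omega$ divides a frozen monomial. Choose
a dominant $M'$ such that $MM'$ is a product of frozen monomials. By (Q2),
each monomial of $\chi_q(L(Z_{i,p}))$ other than the highest one is
right-negative with largest position at least $2r\ell$. A tensor product of
the modules $L(Z_{i,p})$ therefore has only one dominant monomial and is
simple. By~\eqref{eq:sign}, $L(MM')$ has quantum dimension $1$.

Now $L(MM')$ is a composition factor of $L(M)\otimes L(M')$. All other
composition factors have nonnegative quantum dimension, by
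Lemma~\ref{lem:closed} and the first part. The product of the nonnegative
quantum dimensions of $L(M)$ and $L(M')$ is therefore at least $1$.
\end{proof}

\begin{theorem}\label{thm:lee}
Statements \textup{(i)--(iv)} of Theorem~\ref{thm:A} hold. The numbers
$q_{i,m}$, $0\leq m\leq t_i\ell$, form a positive solution of the
restricted $Q$-system. They are symmetric under $m\mapsto t_i\ell-m$ and
strictly increasing for $m\leq\lfloor t_i\ell/2\rfloor$.
\end{theorem}

\begin{proof}
For $m\leq t_i\ell$, the monomial $Y_{i,0}Y_{i,2d_i}\cdots Y_{i,2d_i(m-1)}$
is supported in $[0,2r\ell)$. Thus (i) follows from
Theorem~\ref{thm:positive}. Statements (ii)--(iv) follow from
Corollary~\ref{cor:periodic} and~\eqref{eq:sign}.

Evaluate at $x_0$. We obtain $q_{i,m}>0$ and $q_{i,t_i\ell}=1$, so these
numbers solve the restricted system. The value of $Q_{i,m}^*$ is the
complex conjugate of $q_{i,m}$, so (ii) gives the symmetry. For
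$0<m<t_i\ell$, each factor $Q_{j,k}$ in the last term of~\eqref{eq:Q} has
$k\leq t_j\ell$. Hence $q_{i,m}^2>q_{i,m-1}q_{i,m+1}$, and the ratios
$q_{i,m+1}/q_{i,m}$ strictly decrease. The ratios at $m$ and $t_i\ell-1-m$
have product $1$. The ratio at $m$ therefore exceeds $1$ whenever
$m<t_i\ell-1-m$.
\end{proof}

\begin{example}
Let $\g=\mathfrak{sl}_k$. By~\cite[Theorem~A]{Li26} at $v=1$, the dual
canonical basis of $\mathbb C[\Gr(k,k+\ell)]$ maps to the classes of the
simple modules whose highest monomials involve only $Y_{i,i-2b}$, with
$1\leq i<k$ and $1\leq b\leq\ell$. These positions lie in an interval of
$2\ell+k-3$ integers. By Theorem~\ref{thm:positive}, every dual canonical
basis element has nonnegative image in $\Fus_\ell$. For instance,
$P_{124}P_{356}-P_{123}P_{456}$ in $\mathbb C[\Gr(3,6)]$ maps to
$\chi_{\varpi_1}\chi_{\varpi_2}-1=\chi_{\varpi_1+\varpi_2}$.
\end{example}

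\section{The exponents of the $Y$-system}\label{sec:exponents}

In this section, $\ell\geq2$. We first reduce the linearized $Y$-system to
the linearized $T$-system. We then identify the solutions of the latter
with the first-order deformations that preserve the central element of
Proposition~\ref{prop:central}.

\subsection{The linearized systems}\label{subsec:linear}

Let $\mathcal I$ be the set of triples $k=(i,m,p)$ such that $(i,p)$ is a
site and $0<m<t_i\ell$. Put $k^\pm=(i,m,p\pm2d_i)$. The restricted
$T$-system is obtained from~\eqref{eq:T} by setting
$T_{i,0}=T_{i,t_i\ell}=1$. We write it as
\[
 T_kT_{k^+}=\prod_{l\in\mathcal I}T_l^{A_{kl}}+\prod_{l\in\mathcal I}T_l^{B_{kl}},
 \qquad k\in\mathcal I,
\]
with the two terms in the same order as in~\eqref{eq:T}. The restricted
$Y$-system, in one parity class, has the transposed exponents:
\[
 y_{l^-}y_l=\prod_{k\in\mathcal I}(1+y_k)^{B_{kl}}(1+y_k^{-1})^{-A_{kl}},
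 \qquad l\in\mathcal I.
\]
Every nowhere vanishing solution of the restricted $T$-system gives the
solution $y_k=\prod_lT_l^{B_{kl}-A_{kl}}$ of the $Y$-system;
see~\cite[Section~2]{K​NS11} and~\cite{IIKKN}. By Theorem~\ref{thm:lee},
the numbers $q_{i,m}$ give its positive constant solution.

At this solution, put $\omega_k=y_k/(1+y_k)$. In the variables
$\xi=d\log T$ and $\eta=d\log y$, the linearized systems are
\begin{align}
 \xi_k+\xi_{k^+}&=\sum_l\bigl((1-\omega_k)A_{kl}+\omega_kB_{kl}\bigr)\xi_l,
 \label{eq:linT}\\
 \eta_{l^-}+\eta_l&=\sum_k\bigl((1-\omega_k)A_{kl}+\omega_kB_{kl}\bigr)\eta_k.
 \label{eq:linY}
\end{align}
Let $S$ be the shift $p\mapsto p+2$. We define $\mathsf J$ to be the action
of $S$ on the solutions of~\eqref{eq:linY}. In the cluster realization
of~\cite{IIKKN}, this shift is the cluster transformation used
in~\cite{Miz20}. Thus $\mathsf J$ is conjugate to the Jacobian matrix
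considered there.

\begin{lemma}\label{lem:dimension}
The space $\mathcal V$ of solutions of~\eqref{eq:linT} has dimension
$nr\ell-\sum_id_i$. The eigenvalues of $\mathsf J$, with multiplicities,
are the inverses of those of $S$ on $\mathcal V$.
\end{lemma}

\begin{proof}
The system~\eqref{eq:linT} is given by a square matrix $\mathbf L(S)$ over
$\mathbb C[S^{\pm1}]$, indexed by the pairs $(i,m)$. The
system~\eqref{eq:linY} is given by the transpose of $\mathbf L(S^{-1})$. By
the Smith normal form, if $\det\mathbf L\ne0$, the eigenvalues of $S$ on
$\mathcal V$ are the nonzero roots of $\det\mathbf L$, with multiplicities.
It remains to count these roots.

Assign the center $p+d_i(m-1)$ to the variable $T_{i,m}(p)$, and the center
$p+d_im$ to the relation~\eqref{eq:T}. The two variables on its left side
have centers at offsets $\pm d_i$ from the center of the relation. The
variables in the first term on the right have offset $0$. For a factor
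$D_\jmath$ with $\jmath$ over $j$, the first and last sites of color
$\jmath$ lie at distances strictly between $0$ and $2d_j$ from $p$ and
$p+2d_im$, respectively. Its offset therefore has absolute value less than
$d_j$.

Thus, in each column $(j,m)$, the extreme offsets $\pm d_j$ occur exactly
on the diagonal. The highest and lowest terms of $\det\mathbf L$ come from
the product of the diagonal entries. Their degrees in $S$ differ by
$\sum_jd_j(t_j\ell-1)=nr\ell-\sum_jd_j$.
\end{proof}

\subsection{Deformations of the periodic configuration}

\begin{theorem}\label{thm:exponents}
The characteristic polynomial of $\mathsf J$ is given
by~\eqref{eq:mizuno}.
\end{theorem}

\begin{proof}
Take the constant family $a_{i,p}=q_{i,1}$, and let $\gamma$ and $z$ be as
in Proposition~\ref{prop:central} for $\mu=0$. By~\eqref{eq:sign}, the
element $z$ acts on $V(\varpi_\imath)$ by $\delta_\imath$.

Let $\mathcal E$ be the space of functions $u=(u_s)$ on the sites that are
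periodic in the position with period $2r\kappa$. It has dimension
$nr\kappa$, and $S$ acts on it with characteristic polynomial
$(X^{r\kappa}-1)^n$. For a site $s$ of position $p$ and color $\imath$, put
$f_s=\Ad(g_{0,p})E_\imath$. Since $g_{0,p+2}=\gamma g_{0,p}\sigma^{-1}$,
shifting $s$ by $2$ replaces $f_s$ by $\Ad(\gamma)f_s$. In particular,
$f_s$ is periodic. Define
\[
 \Phi:\mathcal E\longrightarrow\Lie G,\qquad
 \Phi(u)=\sum_{s\text{ in one period}}u_sf_s .
\]
This map intertwines $S^{-1}$ with $\Ad(\gamma)$.

Consider the family $a+\varepsilon u$ over
$\mathbb C[\varepsilon]/(\varepsilon^2)$. Since
$g_\imath(a_s+\varepsilon u_s)=\exp(\varepsilon u_sE_\imath)g_\imath(a_s)$,
its product over one period is $g_{0,2r\kappa}=\exp(\varepsilon\Phi(u))z$.
Suppose that $u\in\ker\Phi$. By periodicity, $g_{p,p+2r\kappa}=z$ for all
$p$. Lemma~\ref{lem:inverse}(b), applied to an interval of length $2\hh$,
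then gives
\[
 T_{i,t_i\ell}(p)=D_\imath(g_{p,p+2r\ell})
 =\delta_\imath D_\imath(g_{p+2r\kappa,\,p+2r\ell})=\delta_\imath^2=1 .
\]
By Lemma~\ref{lem:T}, the minors of $a+\varepsilon u$ solve the restricted
$T$-system. Their logarithmic derivatives define a linear map
$\ker\Phi\to\mathcal V$ commuting with $S$. This map is injective, because
$\ell\geq2$ and $T_{i,1}(p)=a_{i,p}+\varepsilon u_{i,p}$.

By~\eqref{eq:dimG} and Lemma~\ref{lem:dimension},
\[
 \dim\ker\Phi\geq nr\kappa-\dim G=nr\ell-\sum_id_i=\dim\mathcal V .
\]
Hence equality holds, and we have an exact sequence
\[
 0\longrightarrow\mathcal V\longrightarrow\mathcal E
 \xrightarrow{\ \Phi\ }\Lie G\longrightarrow0 .
\]
The characteristic polynomial of $S^{-1}$ on $\mathcal V$ is therefore
$(X^{r\kappa}-1)^n/\det(X-\Ad\gamma)$. By Lemma~\ref{lem:dimension}, it is
also that of $\mathsf J$. Proposition~\ref{prop:central}
and~\eqref{eq:adjoint} at $x=x_0$ now give~\eqref{eq:mizuno}.
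\end{proof}

\begin{example}
Let $\g$ have type $B_2$, with $\alpha_1$ long, and let $\ell=2$. Then
$\kappa=5$, and the positive solution is
\[
 q_{1,1}=2,\qquad (q_{2,1},q_{2,2},q_{2,3})=(\sqrt5,\,3,\,\sqrt5).
\]
Put $c=X^{1/2}+X^{-1/2}$. In the centered variables of
Lemma~\ref{lem:dimension}, the system~\eqref{eq:linT} reads
\begin{align*}
 (c^2-2)\xi_{1,1}&=\tfrac34\xi_{2,2},\qquad
 c\,\xi_{2,1}=c\,\xi_{2,3}=\tfrac35\xi_{2,2}+\tfrac25\xi_{1,1},\\
 c\,\xi_{2,2}&=\tfrac59(\xi_{2,1}+\xi_{2,3})+\tfrac49c\,\xi_{1,1}.
\end{align*}
Its determinant is $c(c^4-3c^2+1)$. Thus
$\det(X-\mathsf J)=(X+1)(X^4+X^3+X^2+X+1)$, and the exponents modulo $10$
are $2,4,5,6,8$. The values of $(\alpha|\rho)$ are $\pm1,\pm2$ on the long
roots and $\pm\frac12,\pm\frac32$ on the short roots. Substituting them
in~\eqref{eq:mizuno} gives the same polynomial.
\end{example}

\begin{thebibliography}{99}

\bibitem{AP95} H.~H. Andersen and J. Paradowski, \emph{Fusion categories
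arising from semisimple Lie algebras}, Comm. Math. Phys. 169 (1995).

\bibitem{CP97} V. Chari and A. Pressley, \emph{Quantum affine algebras at
roots of unity}, Represent. Theory 1 (1997).

\bibitem{Dam98} I. Damiani, \emph{La $R$-matrice pour les alg\`ebres
quantiques de type affine non tordu}, Ann. Sci. \'Ecole Norm. Sup. 31
(1998).

\bibitem{FZ99} S. Fomin and A. Zelevinsky, \emph{Double Bruhat cells and
total positivity}, J. Amer. Math. Soc. 12 (1999).

\bibitem{FM01} E. Frenkel and E. Mukhin, \emph{Combinatorics of
$q$-characters of finite-dimensional representations of quantum affine
algebras}, Comm. Math. Phys. 216 (2001).

\bibitem{FM02} E. Frenkel and E. Mukhin, \emph{The $q$-characters at roots
of unity}, Adv. Math. 171 (2002).

\bibitem{FRS98} E. Frenkel, N. Reshetikhin, and M. Semenov-Tian-Shansky,
\emph{Drinfeld--Sokolov reduction for difference operators and deformations
of $W$-algebras I}, Comm. Math. Phys. 192 (1998).

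\bibitem{FO21} R. Fujita and S.-j. Oh, \emph{Q-data and representation
theory of untwisted quantum affine algebras}, Comm. Math. Phys. 384 (2021).

\bibitem{GHL24} C. Geiss, D. Hernandez, and B. Leclerc,
\emph{Representations of shifted quantum affine algebras and cluster
algebras I, II}, arXiv:2401.04616 and arXiv:2610.37184.

\bibitem{Gle14} A.-S. Gleitz, \emph{On the KNS conjecture in type $E$},
Ann. Comb. 18 (2014).

\bibitem{Her06} D. Hernandez, \emph{The Kirillov--Reshetikhin conjecture
and solutions of $T$-systems}, J. Reine Angew. Math. 596 (2006).

\bibitem{HL10} D. Hernandez and B. Leclerc, \emph{Cluster algebras and
quantum affine algebras}, Duke Math. J. 154 (2010).

\bibitem{IIKKN} R. Inoue, O. Iyama, B. Keller, A. Kuniba, and T. Nakanishi,
\emph{Periodicities of $T$-systems and $Y$-systems, dilogarithm identities,
and cluster algebras I, II}, Publ. Res. Inst. Math. Sci. 49 (2013).

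\bibitem{Kac90} V. Kac, \emph{Infinite dimensional Lie algebras}, 3rd ed.,
Cambridge University Press, 1990.

\bibitem{Kar19} S. Karp, \emph{Moment curves and cyclic symmetry for
positive Grassmannians}, Bull. Lond. Math. Soc. 51 (2019).

\bibitem{Kas02} M. Kashiwara, \emph{On level-zero representations of
quantized affine algebras}, Duke Math. J. 112 (2002).

\bibitem{Kir89} A.~N. Kirillov, \emph{Identities for the Rogers dilogarithm
function connected with simple Lie algebras}, J. Soviet Math. 47 (1989).

\bibitem{KNS11} A. Kuniba, T. Nakanishi, and J. Suzuki, \emph{$T$-systems
and $Y$-systems in integrable systems}, J. Phys. A 44 (2011), 103001.

\bibitem{KNT02} A. Kuniba, T. Nakanishi, and Z. Tsuboi, \emph{The canonical
solutions of the $Q$-systems and the Kirillov--Reshetikhin conjecture},
Comm. Math. Phys. 227 (2002).

\bibitem{Lee13} C.-h. Lee, \emph{A proof of the KNS conjecture: $D_r$
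case}, J. Phys. A 46 (2013), 165201.

\bibitem{Lee17} C.-h. Lee, \emph{Positivity and periodicity of $Q$-systems
in the WZW fusion ring}, Adv. Math. 311 (2017).

\bibitem{Li26} J.-R. Li, \emph{Quantum Grassmannians and quantum
Grothendieck rings in type A}, arXiv:2611.41429.

\bibitem{Lus93} G. Lusztig, \emph{Introduction to quantum groups},
Birkh\"auser, 1993.

\bibitem{Miz20} Y. Mizuno, \emph{Exponents associated with $Y$-systems and
their relationship with $q$-series}, SIGMA 16 (2020), 028.

\bibitem{Nak03} H. Nakajima, \emph{$t$-analogs of $q$-characters of
Kirillov--Reshetikhin modules of quantum affine algebras}, Represent.
Theory 7 (2003).

\bibitem{Saw06} S. Sawin, \emph{Quantum groups at roots of unity and
modularity}, J. Knot Theory Ramifications 15 (2006).

\bibitem{SW21} L. Shen and D. Weng, \emph{Cluster structures on double
Bott--Samelson cells}, Forum Math. Sigma 9 (2021).

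\bibitem{Ste65} R. Steinberg, \emph{Regular elements of semisimple
algebraic groups}, Publ. Math. IH\'ES 25 (1965).

\bibitem{Tak24} R. Takenaka, \emph{Note on exponents associated with
$Y$-systems}, preprint, 2024.

\bibitem{VV25} M. Varagnolo and E. Vasserot, \emph{Representations of
shifted affine quantum groups and Coulomb branches}, arXiv:2503.06262.

\bibitem{Wil15} H. Williams, \emph{$Q$-systems, factorization dynamics, and
the twist automorphism}, Int. Math. Res. Not. (2015).

\bibitem{Zei26} A.~M. Zeitlin, \emph{The $q$-Miura transformation and
fundamental $q$-characters}, arXiv:2611.40362.

\end{thebibliography}
\end{document}
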